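\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}

\title[Smyth's conjecture over number fields]{Smyth's conjecture over number fields and the eigenvalues of regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which systems of linear relations can hold between algebraic numbers that are conjugate over a given number field. The only obstructions are local. For a single relation this proves the number-field version of Smyth's conjecture, formulated by Hardt and Yin. We also determine the eigenvalues of sums of $r$ permutation matrices and of $d$-regular graphs. The proof adapts a compactness argument from multi-marginal optimal transport.
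\end{abstract}

\maketitle

\section{Introduction and results}

Let $K$ be a number field with ring of integers $\cO$. For a place $v$ we write $K_v$ for the completion and $|\cdot|_v$ for the absolute value, which is the ordinary modulus if $v$ is infinite. A tuple $(a_1,\dots,a_n)$ of nonzero elements of $K$, $n\ge2$, is a \emph{Smyth tuple} if
\[
a_1\gamma_1+\dots+a_n\gamma_n=0
\]
for some nonzero algebraic numbers $\gamma_1,\dots,\gamma_n$ that are conjugate over $K$. They need not be distinct. A Smyth tuple satisfies, for every $i$,
\begin{align}
|a_i|_v&\le \max_{j\ne i}|a_j|_v &&\text{at all finite places } v,\label{fin}\\
|a_i|_v&\le \sum_{j\ne i}|a_j|_v &&\text{at all infinite places } v.\label{inf}
\end{align}
Smyth \cite{Sm86} conjectured in 1986 that for $K=\QQ$ these conditions are sufficient. This was proved by Ellenberg and Hardt \cite{EH25}.

What happens over other number fields, and for several relations at once? The question is one about measures with equal marginals. Call a measure on $K^n$ \emph{balanced} if its $n$ marginals coincide. For a subspace $H\subseteq K^n$ let $H^\perp$ be the set of $a\in K^n$ with $\sum a_ix_i=0$ for all $x\in H$.

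\begin{definition}\label{def:real}
A nonzero subspace $H\subseteq K^n$ is \emph{realizable} if one of the following equivalent conditions holds:
\begin{enumerate}[(i)]
\item there are $\gamma_1,\dots,\gamma_n$, conjugate over $K$, with
$\{a\in K^n:\sum a_i\gamma_i=0\}=H^\perp$;
\item there is a balanced probability measure whose support is finite and spans $H$.
\end{enumerate}
\end{definition}

The equivalence goes back to \cite{Sm86} and is proved in Lemma \ref{lem:equiv}. A tuple $a$ is a Smyth tuple precisely when the hyperplane $\sum a_ix_i=0$ contains a realizable subspace.

Hardt and Yin \cite{HY22} proved the analogue of Smyth's conjecture over $\mathbb F_q(t)$. Over number fields, \eqref{fin} and \eqref{inf} are not sufficient when \eqref{inf} is an equality somewhere; the tuple $(1,1,(1+\sqrt{-15})/2)$ is a known example. Hardt and Yin conjectured a corrected criterion, which is Theorem \ref{thm:smyth} below. Ellenberg and Hardt viewed the problem as a Hasse principle for equations in random variables. They passed from local solutions to almost balanced measures and made these exact over $\QQ$, leaving general number fields open. To our knowledge the conjecture has remained open even for the tuples $(1,1,-\lambda)$, where it is Speyer's question about the eigenvalues of a sum of two permutation matrices.

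Our main result is a Hasse principle for any number of relations. Write $H_v\subseteq K_v^n$ for the $K_v$-span of $H$.

\begin{theorem}\label{thm:main}
A nonzero subspace $H\subseteq K^n$ is realizable if and only if the following hold.
\begin{enumerate}[(a)]
\item For every finite place $v$ and every $i$ there is $x\in H_v$ with $x_i=1$ and $|x_j|_v\le1$ for all $j$.
\item For every infinite place $v$, the space $H_v$ is the range of a positive semidefinite Hermitian matrix over $K_v$ with all diagonal entries equal to $1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:smyth}
A tuple $(a_1,\dots,a_n)$ of nonzero elements of $K$ is a Smyth tuple if and only if at least one of the following holds:
\begin{enumerate}[(i)]
\item for every $i$, \eqref{fin} holds and \eqref{inf} holds with strict inequality;
\item $\sum a_i\omega_i=0$ for some roots of unity $\omega_1,\dots,\omega_n\in\overline K$.
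\end{enumerate}
In case \textup{(i)} the $\gamma_i$ can be chosen so that every $K$-linear relation between them is a multiple of the given one.
\end{theorem}

The method also applies to spectra. Every totally real algebraic integer is an eigenvalue of a graph, by Estes \cite{Es92} (see also \cite{BEG94}), and even of a tree, by Salez \cite{Sa15}. Those results do not determine which numbers occur for a prescribed degree. We show that the obvious restriction is the only one.

\begin{theorem}\label{thm:spec}
\begin{enumerate}[(a)]
\item Let $r\ge2$. A complex number $\lambda$ is an eigenvalue of a sum of $r$ permutation matrices if and only if either $\lambda$ is an algebraic integer all of whose conjugates have modulus less than $r$, or $\lambda/r$ is a root of unity.
\item Let $d\ge3$. Every monic polynomial in $\ZZ[t]$ with all roots in $(-d,d)$ divides the characteristic polynomial of a finite, connected, simple, bipartite $d$-regular graph. The eigenvalues of finite $d$-regular graphs are exactly the algebraic integers all of whose conjugates lie in $[-d,d]$.
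\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}

We follow the scheme by which Griessler \cite{Gr18}, adapting an argument of Beiglb\"ock and Juillet \cite{BJ16}, showed that cyclically monotone multi-marginal transport plans are optimal. Linear programming duality gives dual functions on each finite set. These are normalized and bounded from one side by fixing the other coordinates. Tychonoff's theorem then gives dual functions on the whole space, and the bound allows one to integrate them.

Here the one-sided bound comes from a recursion and is polynomial. We integrate against discrete Gaussian measures, which are balanced up to an error smaller than any power of their width. The use of duality to make an almost balanced measure exact is already in \cite{EH25}. The Gaussian estimate is the standard smoothing estimate for lattices, cf.\ \cite{MR07}.

We begin with the equivalence in Definition \ref{def:real}. On a given finite support, being balanced is a homogeneous linear system for the weights, with rational coefficients. Positive weights can therefore be replaced by positive integer weights. We use this several times.

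\begin{lemma}\label{lem:equiv}
Conditions \textup{(i)} and \textup{(ii)} of Definition \ref{def:real} are equivalent.
\end{lemma}

\begin{proof}
Assume (i), and let $L/K$ be a finite Galois extension containing the $\gamma_i$. Choose $g$ uniformly from the Galois group. Independently, choose $\tau$ uniformly from a basis of the $K$-linear forms on $L$. The law of $(\tau(g\gamma_1),\dots,\tau(g\gamma_n))$ is balanced. A vector $a$ annihilates its support if and only if $\sum a_i\gamma_i=0$, so the support spans $H$.

Assume (ii). Pass to integer weights and list the atoms with multiplicity as $x^{(1)},\dots,x^{(m)}$. The $n$ vectors $(x_i^{(s)})_{s\le m}$ are then rearrangements of one another. By Hilbert's irreducibility theorem there is a Galois extension of $K$ with group $S_m$. Let $\beta$ generate a normal basis, and put $\theta_s=\sum_{g(1)=s}g\beta$. The $\theta_s$ are linearly independent over $K$, and $g\theta_s=\theta_{g(s)}$. The numbers $\gamma_i=\sum_sx_i^{(s)}\theta_s$ satisfy (i).
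\end{proof}

The main step is a statement about lattices, which we formulate so that it also covers graphs. Let $V$ and $W$ be finite-dimensional real vector spaces with full lattices $\Lambda\subset V$ and $A\subset W$. Let $p_1,\dots,p_n:V\to W$ be linear maps with
\[
p_i(\Lambda)=A\quad\text{for all } i,
\]
and let $\sim$ be an equivalence relation on $\{1,\dots,n\}$. In this setting a measure $\mu$ on $V$ is \emph{balanced} if $p_i(\mu)=p_j(\mu)$ whenever $i\sim j$.

A \emph{step} from $i$ to $i'$ is a triple $(i,j,i')$ with $j\ne i$, $i'\sim j$ and $i'\ne j$. A nonzero linear form $\ell$ on $W$ \emph{survives} this step if $\ell\circ p_i=\ell'\circ p_j$ for some linear form $\ell'$. The form $\ell'$ is then unique and nonzero, and we may ask whether it survives a further step starting from $i'$.

\begin{proposition}\label{prop}
Assume that
\begin{enumerate}
\item[(G)] some nondegenerate centered Gaussian measure on $V$ is balanced;
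\item[(N)] for some $k\ge 1$, no nonzero linear form survives $k$ consecutive steps.
\end{enumerate}
Then every finite subset of $\Lambda$ lies in the support of a finitely supported balanced measure on $\Lambda$ with integer weights.
\end{proposition}

Sums of balanced measures are balanced, so it suffices to treat a single point $x^0\in\Lambda$, which we now fix.

Give $V$ the Euclidean norm for which the Gaussian in (G) has density $e^{-\pi|x|^2}$. Write $W_i$ for $W$ with the quotient norm induced by $p_i$, and $A_i$ for $A$ as a lattice in $W_i$. The image of the Gaussian under $p_i$ has density $e^{-\pi|y|^2}$ on $W_i$. Hence (G) says that $W_i=W_j$ as Euclidean spaces when $i\sim j$. The adjoint $p_i^*$ is an isometry of $W_i$ onto $(\ker p_i)^\perp$, and $p_ip_i^*$ is the identity.

\begin{definition}
A \emph{tuple} is a family $\varphi=(\varphi_1,\dots,\varphi_n)$ of functions $\varphi_i:A_i\to\RR$ such that $\sum_{j\sim i}\varphi_j=0$ for every $i$. We put
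\[
S\varphi(x)=\varphi_1(p_1x)+\dots+\varphi_n(p_nx),\qquad x\in\Lambda .
\]
The tuple is \emph{$G$-splitting} if $S\varphi\ge0$ on the set $G\subseteq\Lambda$. It is \emph{null} if $S\varphi=0$ on $\Lambda$.
\end{definition}

\begin{lemma}\label{lem:growth}
There are $r_0\ge|x^0|$ and functions $h_i:A_i\to[1,\infty)$ of polynomial growth with the following property. For every $i$ and $y\in A_i$ there is a finite set $G(i,y)\subset\Lambda$ such that
\[
|\varphi_i(y)|\le h_i(y)
\]
for every $G(i,y)$-splitting tuple $\varphi$ satisfying $|\varphi_j(z)|\le1$ for all $j$ and all $z\in A_j$ with $|z|\le r_0$.
\end{lemma}

\begin{proof}
To a step $(i,j,i')$ we attach the map $T=p_jp_i^*:W_i\to W_{i'}$, which has norm at most $1$. Suppose that $|Ty|=|y|\ne0$. Then $p_i^*y$ is orthogonal to $\ker p_j$, so $p_i^*y=p_j^*Ty$. This says that $\langle y,p_i\,\cdot\,\rangle=\langle Ty,p_j\,\cdot\,\rangle$, so the form $\langle y,\cdot\rangle$ survives the step and becomes $\langle Ty,\cdot\rangle$. By (N), the product of the maps attached to $k$ consecutive steps shortens every nonzero vector. There are finitely many such products, so their norms are bounded by some $\kappa<1$.

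Since $p_i(\Lambda)=A$, the group $\Lambda\cap\ker p_i$ is a full lattice in $\ker p_i$. Hence there is a constant $C_0$ such that for all $i$ and $y\in A_i$ we can fix $x=x(i,y)\in\Lambda$ with
\[
p_ix=y,\qquad |x-p_i^*y|\le C_0 .
\]
If $S\varphi(x)\ge0$, then
\begin{equation}\label{rec}
\varphi_i(y)\ \ge\ -\sum_{j\ne i}\varphi_j(p_jx)\ =\sum_{\text{steps }(i,j,i')}\varphi_{i'}(p_jx).
\end{equation}
The last sum has at most $n^2$ terms, and $|p_jx-Ty|\le C_0$ in each of them.

Apply \eqref{rec} $k$ times. This uses $S\varphi\ge0$ at finitely many points, which do not depend on $\varphi$. It bounds $\varphi_i(y)$ from below by a sum of at most $n^{2k}$ terms $\varphi_{i'}(y')$ with
\[
|y'|\le\kappa|y|+kC_0 .
\]
Choose $\theta\in(\kappa,1)$ and $r_0>|x^0|$ such that $\kappa r+kC_0\le\theta r$ for $r\ge r_0$. Let $t(y)$ be the least integer $t\ge0$ with $|y|\le r_0\theta^{-t}$. If $t(y)\ge1$, then $t(y')\le t(y)-1$ for all the points $y'$ above. Induction on $t(y)$ gives
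\[
\varphi_i(y)\ge-n^{2kt(y)},
\]
provided that $S\varphi\ge0$ on a finite set depending only on $i$ and $y$.

Let $G(i,y)$ be the union of these finite sets over the pairs $(j,y)$ with $j\sim i$. From $\sum_{j\sim i}\varphi_j(y)=0$ we get the claim with $h_i(y)=n^{2kt(y)+1}$. This function has polynomial growth because $t(y)=O(\log(2+|y|))$.
\end{proof}

Let $B$ be the finite set of pairs $(i,y)$ with $y\in A_i$ and $|y|\le r_0$. The restrictions of null tuples to $B$ form a subspace $Z$ of $\RR^B$. Fix a complement $Z'$ of $Z$. We call a tuple \emph{normalized} if its restriction to $B$ lies in $Z'$ and has maximum norm $1$. A normalized tuple is never null.

\begin{lemma}\label{lem:finite}
Let $G\subset\Lambda$ be finite with $x^0\in G$. If no balanced measure on $G$ charges $x^0$, then there is a normalized $G$-splitting tuple.
\end{lemma}

\begin{proof}
Suppose that $S\varphi(x^0)\le0$ for all $G$-splitting tuples. By Farkas' lemma there are $c_x\ge0$ with
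\[
S\varphi(x^0)+\sum_{x\in G}c_xS\varphi(x)=0\quad\text{for all tuples }\varphi .
\]
For distinct $i\sim j$, insert the tuple with $\varphi_i=-\varphi_j$ the indicator of a point and all other components zero. This shows that $\delta_{x^0}+\sum c_x\delta_x$ is balanced, contrary to the assumption.

So there is a $G$-splitting tuple with $S\varphi(x^0)>0$. Subtracting a null tuple does not change $S\varphi$, so we may assume that $\varphi|_B\in Z'$. All pairs $(i,p_ix^0)$ belong to $B$, hence $\varphi|_B\ne0$. It remains to rescale.
\end{proof}

\begin{lemma}\label{lem:compact}
If no finitely supported balanced measure on $\Lambda$ charges $x^0$, then there is a normalized $\Lambda$-splitting tuple with $|\varphi_i|\le h_i$ for all $i$.
\end{lemma}

\begin{proof}
For finite $G\subset\Lambda$ let $\cG_G$ be the set of normalized $G$-splitting tuples with $|\varphi_i|\le h_i$ for all $i$. It is a closed subset of the compact space
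\[
\prod_{i}\ \prod_{y\in A_i}[-h_i(y),h_i(y)] .
\]

To see that $\cG_G$ is nonempty, take $r\ge r_0$ with $|x|\le r$ for all $x\in G$. Let $G'$ be the union of $G$, of $\{x^0\}$, and of all $G(i,y)$ with $|y|\le r$. Lemma \ref{lem:finite} gives a normalized $G'$-splitting tuple. By Lemma \ref{lem:growth} it satisfies $|\varphi_i(y)|\le h_i(y)$ for $|y|\le r$. Redefine $\varphi_i(y)$ to be $0$ for $|y|>r$. The result is still a tuple, and its restriction to $B$ and the values of $S\varphi$ on $G$ are unchanged. So it lies in $\cG_G$.

Since $\cG_{G_1\cup G_2}=\cG_{G_1}\cap\cG_{G_2}$, compactness gives a tuple that belongs to every $\cG_G$.
\end{proof}

\begin{lemma}\label{lem:gauss}
A $\Lambda$-splitting tuple of polynomial growth is null.
\end{lemma}

\begin{proof}
For $R\ge1$ let $\mu_R$ give mass $e^{-\pi|x|^2/R^2}$ to each $x\in\Lambda$. Put $\Lambda_i=\Lambda\cap\ker p_i$ and $m=\dim V-\dim W$. The points of $\Lambda$ above $y\in A_i$ are the points $p_i^*y+z$, where $z$ runs through a translate of $\Lambda_i$ in $\ker p_i$. Poisson summation on $\ker p_i$ gives
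\[
p_i(\mu_R)(\{y\})=\frac{R^m}{\operatorname{covol}\Lambda_i}\,e^{-\pi|y|^2/R^2}\bigl(1+\varepsilon_{i,R}(y)\bigr),
\]
where
\[
|\varepsilon_{i,R}(y)|\le\sum_{\xi\in\Lambda_i^*\setminus\{0\}}e^{-\pi R^2|\xi|^2}\le Ce^{-cR^2}.
\]
Here $\Lambda_i^*$ is the dual lattice, and $C,c>0$ do not depend on $y$ or $R$.

We have $\operatorname{covol}\Lambda=\operatorname{covol}\Lambda_i\cdot\operatorname{covol}A_i$. So the main term depends only on the equivalence class of $i$, and its contributions cancel in
\[
\int S\varphi\,d\mu_R=\sum_i\int\varphi_i\,d\,p_i(\mu_R).
\]
All these sums converge absolutely. By the polynomial growth of $\varphi$, what remains is $O(R^{C'}e^{-cR^2})$ for some $C'$. As $S\varphi\ge0$, we obtain for each $x\in\Lambda$
\[
0\le S\varphi(x)\,e^{-\pi|x|^2/R^2}\le\int S\varphi\,d\mu_R\longrightarrow0\qquad(R\to\infty).
\]
Hence $S\varphi(x)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
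If no finitely supported balanced measure charged $x^0$, the tuple from Lemma \ref{lem:compact} would be normalized and, by Lemma \ref{lem:gauss}, null. This is impossible. The weights can be made integers as explained above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H$ be realizable, and let $X$ be a random vector whose law is as in Definition \ref{def:real}(ii). The coordinates of $X$ have a common finite set of values, which is not $\{0\}$. Given a finite place $v$ and an index $i$, choose an atom $x$ for which $|x_i|_v$ is the largest absolute value on this set. Then $x/x_i$ satisfies (a). At an infinite place, the matrix $\mathbb E[XX^*]/\mathbb E|X_1|_v^2$ satisfies (b).

Conversely, assume (a) and (b). Put
\[
\Lambda=H\cap\cO^n,\qquad V=\bigoplus_{v\mid\infty}H_v,\qquad A=\cO,\qquad W=\bigoplus_{v\mid\infty}K_v,
\]
and let $p_i$ be the $i$th coordinate. The set $p_i(\Lambda)$ is an ideal of $\cO$. At a finite place $v$ the completion of $\Lambda$ is $H_v\cap\cO_v^n$, so by (a) this ideal is not contained in any prime. Thus $p_i(\Lambda)=A$.

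For infinite $v$ let $\Sigma_v$ be the matrix in (b), and let $\xi_v$ be independent standard real or complex Gaussian vectors in $K_v^n$. The vector $\Sigma_v^{1/2}\xi_v$ is a nondegenerate Gaussian on $H_v$, and each of its coordinates is standard. Hence the law of $(\Sigma_v^{1/2}\xi_v)_v$ has the same image under all $p_i$.

By (a), no coordinate vanishes identically on $H$. Suppose that $x_j=\omega x_i$ on $H$ for some $\omega\in K$. Then $|\omega|_v=1$ at the finite places by (a), and at the infinite places by (b). By Kronecker's theorem, $\omega$ is a root of unity.

Choose a set $I$ of indices containing one coordinate from each class of proportional coordinates. We apply Proposition \ref{prop} to the maps $p_i$, $i\in I$, declaring all these indices equivalent. We have just checked (G). For distinct $i,j\in I$ the map $(p_i,p_j):H\to K^2$ is onto, and therefore so is $(p_i,p_j):V\to W^2$. Thus $\ell\circ p_i=\ell'\circ p_j$ forces $\ell=0$, and (N) holds with $k=1$.

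We obtain a random vector $X\in\Lambda$ whose support is finite and contains a basis of $H$, and whose coordinates $X_i$, $i\in I$, have the same law. Let $\zeta$ be independent of $X$ and uniform on the finite group of roots of unity in $K$. Then all $n$ coordinates of $\zeta X$ have the same law, and $H$ is realizable.
\end{proof}

\section{Proof of Theorems \ref{thm:smyth} and \ref{thm:spec}}

For a hyperplane, condition (b) of Theorem \ref{thm:main} comes from an elementary fact about polygons.

\begin{lemma}\label{lem:polygon}
Let $b_1,\dots,b_n>0$ satisfy $b_i<\sum_{j\ne i}b_j$ for all $i$. Then there are unit vectors $e_1,\dots,e_n$ that span $\RR^{n-1}$ and satisfy $\sum b_ie_i=0$.
\end{lemma}

\begin{proof}
The hypothesis forces $n\ge3$. For $n=3$ take a triangle. For $n>3$ order the numbers so that $b_1\ge\dots\ge b_n$, and choose $b$ with
\[
\max\{b_{n-1}-b_n,\ b_1-b_2-\dots-b_{n-2}\}<b<\min\{b_{n-1}+b_n,\ b_1+\dots+b_{n-2}\}.
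\]
This is possible because each number on the left is smaller than each number on the right. Both $(b_1,\dots,b_{n-2},b)$ and $(b,b_{n-1},b_n)$ satisfy the hypothesis. By induction there are unit vectors $e_1,\dots,e_{n-2},e$ spanning $\RR^{n-2}$ with $\sum_{i\le n-2}b_ie_i+be=0$. Write $be=b_{n-1}e_{n-1}+b_ne_n$ using a nondegenerate triangle in the plane spanned by $e$ and a new orthogonal direction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smyth}]
Assume (i), and let $H$ be the hyperplane $\sum a_ix_i=0$. Given a finite place $v$ and an index $i$, choose $j\ne i$ with $|a_j|_v\ge|a_i|_v$. The vector with $x_i=1$, $x_j=-a_i/a_j$ and all other entries zero verifies condition (a) of Theorem \ref{thm:main}.

At an infinite place apply Lemma \ref{lem:polygon} to $b_i=|a_i|_v$. The Gram matrix $\Sigma$ of the $e_i$ has unit diagonal, and its range is the hyperplane $\sum b_ix_i=0$. With $D=\operatorname{diag}(b_i/a_i)$, the matrix $D\Sigma D^*$ verifies condition (b). So $H$ is realizable. This shows that $a$ is a Smyth tuple and proves the last assertion of the theorem.

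Assume (ii), with $\omega_i^N=1$ for all $i$. Let $\alpha$ be a root of an Eisenstein polynomial $t^N-\pi$ over $\cO$. The numbers $\gamma_i=\omega_i\alpha$ are roots of the same irreducible polynomial, and $\sum a_i\gamma_i=0$.

Conversely, let $a$ be a Smyth tuple. By Lemma \ref{lem:equiv} there is a finitely supported random vector $X$ in $K^n$, not identically zero, with identically distributed coordinates and $\sum a_iX_i=0$. Evaluating at an atom where $|X_i|_v$ is maximal gives \eqref{fin}. The triangle inequality in $L^2$ gives \eqref{inf}.

Suppose that \eqref{inf} is an equality for some $v$ and $i$. By the equality case of the triangle inequality, every $X_j$ is a constant multiple $\omega_jX_i$ of $X_i$. Evaluation at an atom with $X_i\ne0$ shows that $\omega_j\in K$. Multiplication by $\omega_j$ permutes the finitely many nonzero values of $X_i$, so $\omega_j$ is a root of unity. Finally $\sum a_j\omega_j=0$, which is (ii).
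\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}\textup{(a)}]
An eigenvalue $\lambda$ of $P_1+\dots+P_r$ is an algebraic integer. Its conjugates are also eigenvalues, so they have modulus at most $r$. If a conjugate $\lambda'$ has modulus $r$ and eigenvector $u$, then all $P_ju$ are equal. Hence $\lambda'/r$ is an eigenvalue of $P_1$, and $\lambda/r$ is a root of unity.

Conversely, $r$ times a root of unity is an eigenvalue of $rP$ for a cyclic permutation matrix $P$. The number $0$ is an eigenvalue of $P+P^2+\dots+P^r$ for an $r$-cycle $P$. Now let $\lambda\ne0$ be an algebraic integer whose conjugates have modulus less than $r$. The tuple $(-\lambda,1,\dots,1)$, with $r$ ones, satisfies Theorem \ref{thm:smyth}(i) over $K=\QQ(\lambda)$, so its hyperplane is realizable. List the atoms of a balanced measure with integer weights as the rows of a matrix. The columns $u_0,\dots,u_r$ are rearrangements $u_j=P_ju_0$ of a nonzero vector, and $\sum_{j\ge1}P_ju_0=\lambda u_0$.
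\end{proof}

For graphs we have to balance the values at the two ends of an edge jointly. The Gaussian used below is the restriction to a star of the Gaussian wave on the regular tree, cf.\ \cite{CGHV15}. Assembling a finite graph from balanced stars is a familiar device, see for example \cite{Bo03}.

\begin{proof}[Proof of Theorem \ref{thm:spec}\textup{(b)}]
Let $\lambda$ be an algebraic integer whose conjugates lie in $(-d,d)$, and let $K=\QQ(\lambda)\subset\RR$. Put
\[
\Lambda_0=\{(x_0,\dots,x_d)\in\cO^{d+1}:x_1+\dots+x_d=\lambda x_0\},
\]
and take $\Lambda=\Lambda_0\times\Lambda_0$ and $A=\cO^2$, with $V=\Lambda\otimes\RR$ and $W=A\otimes\RR$. We use $2d$ indices $j^+,j^-$, $1\le j\le d$, with equivalence classes $\{j^+,j^-\}$, and the maps
\[
p_{j^+}(x,y)=(x_0,x_j),\qquad p_{j^-}(x,y)=(y_j,y_0).
\]
Each of them maps $\Lambda$ onto $A$, because $\lambda\in\cO$.

We check (G). Fix an embedding $\sigma:K\to\RR$ and put $\tau=\sigma(\lambda)/d\in(-1,1)$. Let $x_0$ be a standard Gaussian. Let $(\xi_1,\dots,\xi_d)$ be an independent isotropic Gaussian on the hyperplane $\sum\xi_j=0$, scaled so that each $\xi_j$ has variance $1$. Put
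\[
x_j=\tau x_0+\sqrt{1-\tau^2}\,\xi_j .
\]
This is a nondegenerate Gaussian on the hyperplane $\sum_{j\ge1} x_j=\sigma(\lambda)x_0$. The pairs $(x_0,x_j)$ and $(x_j,x_0)$ have the same law. Independent copies for all $\sigma$ and for both factors of $\Lambda$ give (G).

We check (N) with $k=2$. If two indices have opposite signs, their maps depend on different factors of $\Lambda$, and no form survives the corresponding step. Since $d\ge3$, the coordinates $x_0,x_i,x_j$ can be prescribed freely on $\Lambda_0$ for distinct $i,j\ge1$. Hence $\ell\circ p_{i^+}=\ell'\circ p_{j^+}$ forces both $\ell$ and $\ell'$ to depend only on the first component of $W$. Likewise $\ell\circ p_{i^-}=\ell'\circ p_{j^-}$ forces both to depend only on the second. A step through $j^\pm$ ends at $j^\mp$. So if a form survived two steps, the intermediate form would depend only on the first component and only on the second. It would then be zero, which is impossible.

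Proposition \ref{prop} now gives a balanced measure with integer weights that charges the point $(x,0)$, where
\[
x=(x_0,x_1,\dots,x_d)=(0,0,1,-1,0,\dots,0).
\]
List its atoms with multiplicity as $(x^{(s)},y^{(s)})$, $1\le s\le m$. For each $j$ there is a permutation $\pi_j$ with
\[
\bigl(x_0^{(s)},x_j^{(s)}\bigr)=\bigl(y_j^{(\pi_js)},y_0^{(\pi_js)}\bigr)\quad\text{for all } s .
\]
Take vertices $b_{s,c}$ and $w_{s,c}$ with $1\le s\le m$ and $c\in\ZZ/d\ZZ$. Join $b_{s,c}$ to $w_{\pi_js,\,c+j}$ for $j=1,\dots,d$. This graph is simple, bipartite and $d$-regular. Define
\[
u(b_{s,c})=x_0^{(s)},\qquad u(w_{s,c})=y_0^{(s)} .
\]
The neighbors of $b_{s,c}$ carry the values $x_1^{(s)},\dots,x_d^{(s)}$, and those of $w_{s,c}$ carry $y_1^{(s)},\dots,y_d^{(s)}$. Thus $u$ satisfies the eigenvalue equation for $\lambda$. Pass to the component of a vertex $b_{s,c}$ that comes from the atom $(x,0)$. We obtain a connected graph with a nonzero $\lambda$-eigenvector that vanishes at both ends of some edge.

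Now let $q=q_1\cdots q_N$ be a monic integer polynomial with roots in $(-d,d)$, written as a product of monic irreducible factors. Choose a root $\lambda_l$ of each $q_l$, using the same root for equal factors. Take disjoint graphs $\Gamma_l$ as above, with eigenvectors $u_l$ vanishing at both ends of an edge $b_lw_l$. Replace the edges $b_lw_l$ by the edges $b_lw_{l+1}$, with indices modulo $N$.

A regular bipartite graph of degree at least $2$ has no bridge, so the new graph is connected. It is also simple, bipartite and $d$-regular. Each $u_l$, extended by zero, is still an eigenvector, and these vectors have disjoint supports. Hence $q$ divides the characteristic polynomial.

Finally, $\pm d$ are eigenvalues of the complete bipartite graph $K_{d,d}$, and an algebraic number with a conjugate $\pm d$ equals $\pm d$. So every algebraic integer with all conjugates in $[-d,d]$ occurs. Conversely, the adjacency matrix of a $d$-regular graph is a symmetric integer matrix of norm $d$, so no other number occurs.
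\end{proof}

\end{document}
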